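# Frozen uniform oriented matroids from the zones of Delaunay tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cordovil and Las Vergnas conjectured that any two uniform oriented matroids of the same rank and size are joined by a sequence of mutations. We disprove this conjecture in every rank $r\ge4$, by constructing uniform oriented matroids with bases whose signs no sequence of mutations can change. We start from the bisector arrangement that carries the centers of all weighted Delaunay configurations of a point set in $\mathbb R^3$. Its triple lines correspond to the zones of a regular fine zonotopal tiling. We perturb each of these lines separately, subject to one matching condition per tile, so that the resulting signs hold each other in place.

## 1 Introduction

When a configuration of vectors moves generically, its oriented matroid changes by *mutations*, each of which reverses the sign of one basis. Following a quantity through these steps is a standard method in discrete geometry; a recent example is the $g$-matrix of Streltsova and Wagner [1]. Cordovil and Las Vergnas conjectured that mutations connect all uniform oriented matroids of a given rank and size, realizable or not (see [2] and [3, Section 7.3]).

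The conjecture holds in rank three by a theorem of Ringel [4]. Knauer and Marc [5] checked it by computer, up to relabeling and reorientation, for at most nine elements. The known negative results concern mutations that keep a minor fixed. Mnëv and Richter-Gebert [6] found oriented matroids with disconnected extension spaces, and Liu [7, 8] found a three-dimensional zonotope, with many parallel and coplanar generators, whose fine tilings are not connected by flips. We know of no earlier counterexample in which every basis is free to mutate.

In this work we construct one. Our construction has a parallel in the treatment of Delaunay configurations by Barucq, Calandra, Diaz and Frambati [9]. They regard the configurations of all orders as the tiles of one fine zonotopal tiling, and show that their results on splines need only the matching of adjacent tiles, and no global height function. When a height function does exist, they use the centers of the tiles to prove that certain orientations of the adjacency graph have no cycle. These centers also appear in our arrangement, but we order the tiles of each zone independently of the other zones. A local matching condition still yields an oriented matroid, and the cyclic patterns that now become possible prevent mutations.

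Two ingredients come from earlier work. The blocking of one triangle of a tetrahedron by the other three is the mechanism of Liu's example [7], which we adapt to uniform oriented matroids. The covering trick in Lemma 3.3 is due to Hodkinson and Otto [10].

### 1.1 Notation

We write small sets without braces, as in $xyz$, and we write $t+l$ for $t\cup\{l\}$. For a set $S$ of vectors in $\mathbb R^5$, $\operatorname{vol}(S)$ is the $|S|$-dimensional volume of the parallelepiped they span. The sign of the determinant of five vectors is $[p_1,\dots,p_5]$. The last coordinate on $\mathbb R^5$ is denoted by $\omega$.

### 1.2 Chirotopes and mutations

We refer to [3] for background. Let $\chi$ be an alternating function, with values $\pm1$, on the $r$-tuples of distinct elements of a finite set. Given distinct elements $a_1,\dots,a_{r-2},e_0,e_1,e_2,e_3$, put $\langle ij\rangle:=\chi(a_1,\dots,a_{r-2},e_i,e_j)$.

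**Theorem 1.1** (three-term Grassmann–Plücker relations [3, Theorem 3.6.2]). *The function $\chi$ is a uniform chirotope of rank $r$ if and only if, for all such choices,*
$$\langle01\rangle\langle23\rangle=\langle03\rangle\langle12\rangle\quad\Longrightarrow\quad\langle02\rangle\langle13\rangle=\langle01\rangle\langle23\rangle. \tag{1.1}$$

In particular, for $r=4$ it suffices that the restriction of $\chi$ to every six elements be realizable by vectors.

A uniform oriented matroid is a pair $\pm\chi$, and its *bases* are all the $r$-subsets. Two chirotopes differ by a *mutation* if they differ on exactly one basis. A basis is *frozen* in $\chi$ if it keeps its sign along every sequence of mutations starting at $\chi$.

When the hypothesis of (1.1) is satisfied, we say that each of the two bases $\langle02\rangle$ and $\langle13\rangle$ is *held* by the four bases occurring in the hypothesis.

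**Lemma 1.2.** *Let $\mathcal S$ be a set of bases, each of which is held in $\chi$ by four members of $\mathcal S$. Then all members of $\mathcal S$ are frozen.*

*Proof.* Consider the first mutation in a sequence that changes some $B\in\mathcal S$. The four bases holding $B$ have their original signs both before and after this step. By (1.1), the corresponding product $\langle02\rangle\langle13\rangle$ is unchanged. This is impossible, since exactly one of its factors changes. ∎

### 1.3 Tiles, zones and labels

Take generic points $a_v\in\mathbb R^3$ with a generic height function $h$, and put $p_v:=(a_v,h(a_v),1)\in\mathbb R^5$. Every four points determine a weighted Delaunay configuration, that is, a tile of the regular fine zonotopal tiling of [9, Section 3]. The center of the tile, used in the proof of [9, Lemma 3.4], encodes the hyperplane spanned by the four vectors $p_v$. The tiles containing a triple $t$ form a *zone*, and their centers lie on a line. In the rank four arrangement with normal vectors $p_y-p_x$, the three planes of a triple meet along this line, and the six planes of a tile meet at its center.

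The tiles of a zone are met in order by rotating a hyperplane around $t$, starting from the vertical position. We allow an arbitrary starting position.

**Definition 1.3.** A *label* of a triple $t$ of independent vectors in $\mathbb R^5$ is a unit vector $n_t$ orthogonal to them. For a further vector $l$, put $s(t;l):=\operatorname{sign}\langle n_t,l\rangle$. All signs below are assumed to be nonzero.

1. A vector $q$ lies *between $p$ and $p'$ around $t$* if $s(t;p)\,[t,q,p']=s(t;p')\,[t,p,q]$.
2. A 4-set $Q$ with labeled triples has four signs $s(Q\setminus l;\,l)$, $l\in Q$. It is *forbidden* if they are all equal. If one sign differs from the other three, its triple is *locked* in $Q$.
3. A *wheel* $(x,z;a,b,c)$ is a 5-set with labeled triples such that
$$\prod s(xzp;q)=+1, \tag{1.2}$$
where the product runs over the six ordered pairs of distinct $p,q\in\{a,b,c\}$.

A 4-set has a locked triple exactly when the product of its four signs is $-1$.

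If all labels are orthogonal to one vector $e$, as in the Delaunay case, then $s(xzp;q)=\pm[x,z,p,e,q]$ with a sign depending only on $p$. The product in (1.2) is then $-1$. Wheels can therefore appear only after the common vertical direction has been given up.

## 2 Oriented matroids from labeled graphs

We first recall the realizable case, which follows by joining two configurations by a generic path.

**Theorem 2.1** (Roudneff and Sturmfels [2]). *Any two realizable uniform chirotopes of the same rank on the same set are connected by mutations.*

Thus a realizable chirotope has no frozen basis. Our main result is the following.

**Theorem 2.2.** *There is a uniform chirotope of rank four with a frozen basis.*

This differs from Liu's example in two respects. No minor is kept fixed, so every sign used to hold another one must itself be held. Moreover, there are no parallel or coplanar elements, so the order of the vertices along a line can change and must also be controlled.

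**Corollary 2.3.** *For every $r\ge4$ and all sufficiently large $n$, some uniform oriented matroid of rank $r$ on $n$ elements cannot be transformed into a realizable one by mutations. The mutation graph is therefore disconnected, even up to relabeling and reorientation.*

*Proof.* Every uniform chirotope has a uniform single-element extension and, by duality, a uniform single-element lifting [3, Section 7.2]. A mutation induces on each minor either a mutation or no change. Hence Theorem 2.2 gives a chirotope with a frozen basis for every $r\ge4$ and all large $n$. If it could be mutated into a realizable chirotope, Theorem 2.1 would let us continue to one with the opposite sign on that basis. Finally, relabeling and reorientation preserve realizability. ∎

By Ringel's theorem, the range $r\ge4$ is best possible.

### 2.1 The chirotope of a labeled graph

Let $G$ be a finite graph whose vertices are placed at generic points $p_v$ of the hyperplane $\omega=1$. Write $xy$ for an edge oriented from $x$ to $y$, and put $v_{xy}:=p_y-p_x\in\ker\omega$. Suppose that every triangle $t$ of $G$ has a label $n_t$, with $\langle n_t,v_e\rangle\ne0$ for every edge $e$ not contained in $t$.

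The ground set of our chirotope is the edge set of $G$. Each edge has a reference orientation, and reversing an edge changes the sign of $\chi$.

**Proposition 2.4.** *If no 4-clique of $G$ is forbidden, there is a uniform chirotope $\chi$ of rank four on the edges of $G$ such that*
$$\chi(xa,xb,xc,xd)=[x,a,b,c,d], \tag{2.1}$$
$$\chi(xy,xz,yz,e)=\operatorname{sign}\langle n_{xyz},v_e\rangle \tag{2.2}$$
*whenever the edges shown exist and are distinct.*

*Proof.* On $\ker\omega$ we use the determinant $D(v_1,\dots,v_4):=\det(p,v_1,\dots,v_4)$, which does not depend on the point $p$ with $\omega(p)=1$.

A *perturbation* assigns vectors $\epsilon_{xy}=-\epsilon_{yx}\in\ker\omega$ to a set of edges. Write $\epsilon(C)$ for their sum around an oriented cycle $C$, and put $\tilde v_e:=v_e+\tau\epsilon_e$. For a triangle $t=xyz$, the linear form
$$N^\epsilon_t(v):=\det(p_x,p_y,p_z,\epsilon(xyz),v)$$
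does not depend on the order of $x,y,z$. As $\epsilon(xyz)$ varies, it runs over all forms vanishing on $t$. Adding up the vectors of a cycle gives
$$D(\tilde v_{xy},\tilde v_{xz},\tilde v_{yz},\tilde v_e)=\tau N^\epsilon_t(v_e)+O(\tau^2), \tag{2.3}$$
$$D(\tilde v_{12},\tilde v_{23},\tilde v_{34},\tilde v_{41})=\tau\det(p_1,p_2,p_3,p_4,\epsilon(1234))+O(\tau^2). \tag{2.4}$$

*A perturbation for each tile.* Let $Q=1234$ be the vertex set of a 4-cycle, and put $\eta(C):=\det(p_1,p_2,p_3,p_4,\epsilon(C))$. For those triangles that are present in $G$,
$$N^\epsilon_{234}(p_1)=\eta(234),\quad N^\epsilon_{134}(p_2)=-\eta(134),\quad N^\epsilon_{124}(p_3)=\eta(124),\quad N^\epsilon_{123}(p_4)=-\eta(123). \tag{2.5}$$
If $Q$ is a clique, these four numbers can be any numbers with sum zero. Otherwise there are at most two of them, and they are arbitrary. No clique is forbidden, so there is a perturbation $\epsilon^Q$ of the edges within $Q$ for which the numbers (2.5) have the signs $s(Q\setminus l;l)$. We choose it generically, so that $\eta$ is nonzero on the 4-cycles.

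*Definition of $\chi$.* Four edges form a forest, contain exactly one triangle, or form a 4-cycle. On a forest, let $\chi$ be the sign of $D$ on the unperturbed vectors. This is nonzero by genericity, and it gives (2.1). In the second case use (2.2). On a 4-cycle with vertex set $Q$, use the sign of the coefficient of $\tau$ in (2.4) for $\epsilon^Q$.

*Verification.* Let $F$ be a set of six edges. By Theorem 1.1, it suffices to find a perturbation of $F$ that realizes $\chi|_F$ for small $\tau>0$.

If $F$ is the complete graph on $Q$, take $\epsilon^Q$. Otherwise the cycle space of $F$ has dimension at most two. By (2.3) and (2.4), it is enough to make $N_t^\epsilon$ a positive multiple of $\langle n_t,\cdot\rangle$ for each triangle $t$ of $F$, and to obtain the right sign on each 4-cycle of $F$. If the cycles of length at most four are linearly independent, we prescribe $\epsilon(C)$ on each of them separately. There are only two other cases.

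- The graph $F$ contains two triangles with a common edge, on a vertex set $Q$. Choose the two positive multiples so that the two numbers (2.5) agree with those of $\epsilon^Q$. Then $\eta$ agrees on the 4-cycle as well.
- The graph $F$ is $K_{2,3}$, with 4-cycles $C_1$, $C_2$ and $C_3=C_1-C_2$. Their vertex sets span different hyperplanes with a common point in $\omega=1$, so the three linear forms in (2.4) are pairwise non-proportional on $\ker\omega$. Choose $\epsilon(C_2)$ to obtain the sign on $C_2$, and then $\epsilon(C_1)$ to obtain the signs on $C_1$ and $C_3$. ∎

### 2.2 Rules for holding a basis

We use two kinds of bases of $\chi$. For a 4-clique $Q=t+l$ and $x\in t$, let $T(t,xl)$ consist of the three edges of $t$ and the edge $xl$. These are the twelve *triangle bases* of $Q$. Let $R(x;a,b,c,d):=\{xa,xb,xc,xd\}$. The *star* of a wheel $(x,z;a,b,c)$ is $R(x;z,a,b,c)$.

**Lemma 2.5.** *If $t$ is locked in the clique $Q=t+l$ and $j\in t$, then $T(t,jl)$ is held by four triangle bases of $Q$.*

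*Proof.* Let $t=ijk$ and $\sigma:=s(t;l)$. In (1.1), take $(a_1,a_2)=(ji,jk)$ and $(e_0,e_1,e_2,e_3)=(ik,il,jl,kl)$. By (2.2), $\langle01\rangle=\langle03\rangle=\sigma$, and
$$\langle12\rangle=-\chi(ji,jl,il,jk)=-s(ijl;k)=\sigma,\qquad \langle23\rangle=-\chi(jk,jl,kl,ji)=-s(jkl;i)=\sigma .$$
These four triangle bases hold $\langle02\rangle$, which is $T(t,jl)$. ∎

**Lemma 2.6.** *Let $t=xyz$, let $t+p+q$ and $t+q+p'$ be 5-cliques, and let $q$ lie between $p$ and $p'$ around $t$. Then both $T(t,xq)$ and $R(x;y,z,p,p')$ are held by*
$$T(t,xp),\qquad T(t,xp'),\qquad R(x;y,z,p,q),\qquad R(x;y,z,q,p').$$

*Proof.* Take $(a_1,a_2)=(xy,xz)$ and $(e_0,e_1,e_2,e_3)=(yz,xp,xq,xp')$. By (2.1) and (2.2), the hypothesis of (1.1) is the definition of betweenness. ∎

The next lemma allows Lemma 2.6 to be applied to the star of any wheel.

**Lemma 2.7.** *Let $(x,z;a,b,c)$ be a wheel and $u$ a further vector in general position. After a cyclic permutation of $a,b,c$, the vector $u$ lies between $b$ and $c$ around $xza$.*

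*Proof.* The conclusion says that
$$s(xza;b)\,s(xza;c)\,[x,z,a,b,u]\,[x,z,c,a,u]=+1 .$$
Multiply the three cyclic versions of the left-hand side. Each bracket occurs twice, so the product is $+1$ by (1.2). The three factors cannot all be $-1$. ∎

## 3 A finite graph closed under the holding rules

The rules of Section 2.2 hold a basis at the cost of new vertices, whose bases must be held in turn. To close this process in a finite graph, we need to keep the configurations from degenerating and to avoid accidental forbidden cliques. We treat these two problems in Sections 3.1 and 3.2.

### 3.1 Margins

From now on we use unit vectors, and we fix
$$\beta:=10^{-2},\qquad m:=\beta^4/4,\qquad \mu:=\beta^7 .$$
A set of at most four unit vectors is *thick* if each nonempty subset of size $k$ has volume at least $\beta^{k-1}$. A thick set of size at most three remains thick when we add a unit vector at distance at least $\beta$ from its span. The *margin* of a labeled triple $t$ at $l$ is
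$$\rho(t;l):=\operatorname{vol}(t)\,|\langle n_t,l\rangle| .$$

A 4-set $Q$ is *sound* if it is thick, it has a locked triple, and the margins $\rho(Q\setminus l;l)$ of the other three triples are all at least $\mu$, with at least two of them at least $m$. A wheel $(x,z;a,b,c)$ is *sound* if its three 4-subsets containing $x$ and $z$ are sound.

**Lemma 3.1.** *Let $P$ be a finite set of unit vectors, any five of them independent, and let $t\subset P$ be a triple. There is a label of $t$, orthogonal to no vector of $P\setminus t$, with either one of the following properties.*

1. *For up to three given $p\in P\setminus t$, we have $\rho(t;p)\ge\frac14\operatorname{vol}(t+p)$, and the sign at one of them is prescribed.*
2. *For two given $p,q\in P\setminus t$, both signs are prescribed, and both margins are at least $\frac14\operatorname{vol}(t+p+q)$.*

*Proof.* Let $\bar p$ be the projection of $p$ to the plane $t^\perp$. Then $\rho(t;p)=\operatorname{vol}(t+p)\,|\cos\angle(n_t,\bar p)|$.

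For (1), the lines orthogonal to the projections leave a sector of angle at least $\pi/3$. On its bisector, all the cosines have absolute value at least $1/2$. Replace $n_t$ by $-n_t$ if necessary.

For (2), let $\varphi:=\angle(\bar p,\bar q)$. The prescribed signs define a sector of angle $\varphi$ or $\pi-\varphi$. On its bisector, both cosines have absolute value at least $\frac12\sin\varphi$. Moreover, $\operatorname{vol}(t+p)\sin\varphi\ge\operatorname{vol}(t+p+q)$, and likewise for $q$.

In both cases a small rotation makes all remaining signs nonzero. ∎

The next lemma shows that the smaller threshold $\mu$ is never lost.

**Lemma 3.2.** *There is $\delta\in(0,\beta]$ with the following property. Let $xzyl$ be thick, and let $Y:=xzy$ and $L:=xzl$ have labels such that $\rho(Y;l)$ and $\rho(L;y)$ are both at least $\mu$, and one of them is at least $m$. Then there are spherical caps $U^-,U^+$ of radius $\delta$ such that $l$ lies between $w^-$ and $w^+$ around $Y$ for all $w^\pm\in U^\pm$, and every $w\in U^-\cup U^+$ satisfies:*

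- (a) *$w$ is at distance greater than $\beta$ from the span of $Y$ and from the span of $L$;*
- (b) $\rho(L;w)>\mu$;
- (c) *$\rho(xzw;y)>\mu$ when $xzw$ is given a label orthogonal to $l$.*

*Proof.* We first find a vector $w\perp n_Y$ satisfying (a)–(c). Let $E$ be the three-dimensional space orthogonal to $x$ and $z$, and let $\bar y,\bar l$ be the projections of $y,l$ to $E$. Both labels lie in $E$. The plane $H:=E\cap n_Y^\perp$ contains $\bar y$. If $\psi$ is the angle between $\bar l$ and $H$, then
$$\rho(Y;l)=\operatorname{vol}(Y)\,|\bar l|\sin\psi\ge\beta^3\sin\psi .$$

Measure directions in $H$ modulo $\pi$, so that the projection of $\bar l$ has direction $0$ and $\bar y$ has direction $-\gamma$, with $0\le\gamma\le\pi/2$. If that projection vanishes, take $\gamma=0$. Let $w\in H$ be a unit vector of direction $\theta\in\{\pi/12,\pi/6\}$. Its distances from the spans of $Y$ and $L$ are
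$$A=\sin(\theta+\gamma),\qquad B=\sqrt{\sin^2\theta+\cos^2\theta\sin^2\psi}.$$
Both exceed $1/4$, which proves (a).

Let $S$ be the sine of the angle between $n_Y$ and $n_L$. This is the length of the projection of $n_L$ to $H$, so $S\ge|\langle n_L,\bar y\rangle|\ge\rho(L;y)$. By symmetry $S\ge\rho(Y;l)$, and hence $S\ge m$. One of the two values of $\theta$ is at least $\pi/24$ away from the direction in $H$ orthogonal to $n_L$. For this value,
$$\rho(L;w)\ge\beta^2m\sin(\pi/24)>\beta^6/32>\mu,$$
which proves (b).

For the label in (c), we have
$$\rho(xzw;y)=\frac{\operatorname{vol}(xzw)\operatorname{vol}(xzylw)}{\operatorname{vol}(xzlw)}=\frac{A\,\rho(Y;l)}{|\bar l|\,B}\ge\frac AB\,\rho(Y;l).$$
If $\sin\psi\ge\beta^3/2$, this is at least $\beta^6/8>\mu$. Otherwise, the inequalities
$$\beta^6\le\operatorname{vol}(xzyl)^2\le\sin^2\angle(\bar y,\bar l)\le\sin^2\gamma+\sin^2\psi$$
give $\sin\gamma\ge\beta^3/2$. Since $\pi/6\le2\theta+\gamma\le5\pi/6$, we obtain
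$$A^2-B^2\ge\sin\gamma\,\sin(2\theta+\gamma)-\sin^2\psi\ge\beta^3/4-\beta^6/4>0 .$$
Thus $\rho(xzw;y)>\rho(Y;l)\ge\mu$, which proves (c).

On a small neighborhood of $w$, conditions (a)–(c) persist and the sign $[Y,l,\cdot\,]$ is constant and nonzero. Choose two closed caps in this neighborhood, strictly on opposite sides of $n_Y^\perp$. Betweenness then follows from Definition 1.3.

All the conclusions are strict inequalities, so the same caps work for all nearby data $(x,z,y,l,n_Y,n_L)$. The hypotheses define a compact set of data, and therefore one radius $\delta$ serves for all of them. ∎

We now fix a finite set $P$ of unit vectors in the open hemisphere $\omega>0$, any five of them independent, that meets $U\cup(-U)$ for every cap $U$ of radius $\delta$. The conclusions of Lemma 3.2 are unchanged when a vector $w^\pm$ is negated, so both can be taken in $P$.

We also have:

$(*)$ *For any 13 linear hyperplanes, some vector of $P$ is at distance at least $\beta$ from all of them.*

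Indeed, a coordinate of a uniform point of $S^4$ has density at most $3/4$. The points within $2\beta$ of one of the hyperplanes therefore have measure at most $39\beta<1$. Take a cap of radius $\delta$ centered outside this set.

For a triple $t\subset P$, consider the labels orthogonal to no vector of $P\setminus t$. Call two of them equivalent if, at each vector of $P\setminus t$, they have the same sign and reach the same thresholds among $\mu$ and $m$. Let $\Lambda_t$ be a set of representatives of the finitely many classes. Whenever we choose a label below, we replace it by its representative.

### 3.2 The graph

**Lemma 3.3.** *There are a finite graph $G$, a map $\pi$ from its vertices to $P$ that is injective on cliques, and a label in $\Lambda_{\pi(t)}$ for every triangle $t$, such that:*

1. *no 4-clique is forbidden;*
2. *if $S$ is a clique with $|S|\le5$ and $p\in P\setminus\pi(S)$, and if the triples of $\pi(S)+p$ containing $p$ are labeled so that no 4-subset is forbidden, then some vertex $v$ with $\pi(v)=p$ extends $S$ to a clique carrying these labels.*

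*Proof.* Let $X$ be the complete multipartite graph on $P\times\{1,\dots,N\}$, with one class for each element of $P$. Label its triangles independently and uniformly from the sets $\Lambda_t$. There are $O(N^5)$ choices of $S$, $p$ and new labels. For each choice, the $N$ vertices over $p$ succeed independently, each with probability at least $(\max_t|\Lambda_t|)^{-10}$. For large $N$, we can therefore fix a labeling in which every such choice is realized.

Let $\mathcal B$ be the set of forbidden 4-cliques of $X$. A vertex of $G$ is a pair $(x,\phi)$, where $x$ is a vertex of $X$ and $\phi$ assigns one of three colors to each $B\in\mathcal B$ containing $x$. Join $(x,\phi)$ and $(x',\phi')$ if $x$ and $x'$ are adjacent and $\phi(B)\ne\phi'(B)$ for every $B\in\mathcal B$ containing both. The map $\pi$ and the labels are inherited from $X$.

A clique over some $B\in\mathcal B$ would need four different colors, which proves (1).

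For (2), project $S$ to $X$ and choose a vertex $x$ there that realizes the required labels. The enlarged clique contains no member of $\mathcal B$. Each $B\in\mathcal B$ containing $x$ thus contains at most two vertices of the projection of $S$, and a third color is available for $\phi(B)$. Put $v:=(x,\phi)$. ∎

Within a clique of $G$, we identify the vertices with their images in $P$.

### 3.3 Extending sound cliques

**Proposition 3.4.** *Let $Q=Y+l$ be a sound 4-clique in which $Y$ is not locked, and let $x\in Y$. We can write $Y=xzy$ and find vertices $w^-,w^+$ such that $l$ lies between them around $Y$, and both $(x,z;y,l,w^\pm)$ are cliques forming sound wheels.*

*Proof.* At most one of the two triples of $Q$ containing $x$ and $l$ is locked. Choose $z$ so that $L:=xzl$ is not locked. Then $s(Y;l)=s(L;y)$, and Lemma 3.2 provides $w^\pm\in P$.

Let $w$ be either of these vectors, and put $W:=xzw$, $\sigma:=s(Y;w)$ and $\sigma':=s(L;w)$. We label the six new triples as follows.

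- Give $W$ the label orthogonal to $l$ with $s(W;y)=-\sigma$. Rotate it slightly so that $s(W;l)=-\sigma'$ and no sign vanishes. By (c), we keep $\rho(W;y)>\mu$.
- By Lemma 3.1(1), arrange that
$$s(xyw;z)=s(zyw;x)=-\sigma,\qquad s(xlw;z)=s(zlw;x)=\sigma' .$$
The sets $Y+w$ and $L+w$ are thick by (a), so these four margins are at least $\beta^3/4\ge m$.
- By Lemma 3.1(2), arrange that $s(ylw;x)=-s(xyl;w)$ and $s(ylw;z)=-s(zyl;w)$.

In $Y+w$ the triple $Y$ is locked, and in $L+w$ the triple $W$ is locked. Both sets are sound, the second by (b). The other two new 4-sets are not forbidden, by the choice of the label of $ylw$. The product (1.2) is
$$\big(s(Y;l)s(L;y)\big)\big(s(Y;w)s(W;y)\big)\big(s(L;w)s(W;l)\big)=(+1)(-1)(-1)=+1 .$$
Lemma 3.3(2) now gives the required vertex of $G$. ∎

**Proposition 3.5.** *Let $(x,z;a,b,c)$ be a clique forming a sound wheel. After a cyclic permutation of $a,b,c$, there is a vertex $u$ lying between $b$ and $c$ around $xza$ such that $(x,u;z,a,b)$ and $(x,u;z,a,c)$ are cliques forming sound wheels.*

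*Proof.* By $(*)$, choose $u\in P$ at distance at least $\beta$ from the spans of $xzab$, $xzac$ and $xzbc$, and from the ten hyperplanes $n_t^\perp$ of the wheel. By Lemma 2.7, we may assume that $u$ lies between $b$ and $c$ around $xza$.

For distinct $p,q\in\{z,a,b,c\}$, the set $xupq$ is thick and $\rho(xpq;u)\ge\beta^3$. Each of the sets $xzabu$, $xzacu$ and $xzbcu$ has volume at least $\beta^4$. Hence all margins obtained from Lemma 3.1 in the first three steps below are at least $m$. We label the ten new triples in the following order.

1. Label $xuz$ with margins at least $m$ at $a,b,c$. Label $xua$ with margins at least $m$ at $z,b,c$.
2. Label $xub$, prescribing its signs at $z$ and $a$ so that $(x,u;z,a,b)$ satisfies (1.2). Treat $xuc$ and $(x,u;z,a,c)$ in the same way.
3. For $pq\in\{za,zb,zc,ab,ac\}$, label $upq$, prescribing its sign at $x$ so that the four signs of $xupq$ have product $-1$. For three of these triples, prescribe a second sign as well:
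$$s(uab;z)=-s(zab;u),\qquad s(uac;z)=-s(zac;u),\qquad s(uzb;c)=-s(zbc;u).$$
4. Label $ubc$ so that $s(ubc;x)=-s(xbc;u)$ and $s(ubc;a)=-s(abc;u)$.

The five sets $xupq$ of step 3 are thick, have a locked triple, and have all four margins at least $m$. They are therefore sound, and so are the two new wheels.

The remaining 4-sets containing $u$ are $uzab$, $uzac$, $uzbc$, $uxbc$ and $uabc$. Each has two different signs by steps 3 and 4. Lemma 3.3(2) completes the proof. ∎

### 3.4 Proof of Theorem 2.2

The graph $G$ contains a sound 4-clique. To obtain one, choose a thick 4-set in $P$ by $(*)$. Label its triples by Lemma 3.1(1), with margins at least $m$ and signs of product $-1$. Then apply Lemma 3.3(2) four times, starting from the empty clique.

Place each vertex $v$ at $\pi(v)/\omega(\pi(v))$. This positive rescaling changes no sign. Move the vertices slightly within $\omega=1$ into generic position, and move each label slightly to a generic unit vector orthogonal to its new triple. The signs $s(t;l)$ on 4-cliques and the determinant signs on 5-cliques are finite in number and nonzero, so they are preserved. Proposition 2.4 therefore gives a uniform chirotope $\chi$ of rank four on the edges of $G$. We continue to call sound those cliques that were sound before this move.

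Let $\mathcal S$ consist of the triangle bases of all sound 4-cliques and the stars of all sound wheels in $G$. It is nonempty, and each of its members is held by four members of $\mathcal S$:

- A triangle basis whose triangle is locked is held by triangle bases of the same clique, by Lemma 2.5.
- Consider $T(Y,xl)$, where $Y$ is not locked in the sound clique $Y+l$. Take $w^\pm$ from Proposition 3.4. By Lemma 2.6, this basis is held by the two bases $T(Y,xw^\pm)$ and the two bases $R(x;z,y,l,w^\pm)$. The former are triangle bases of the sound cliques $Y+w^\pm$, and the latter are stars of sound wheels.
- Consider the star of a sound wheel $(x,z;a,b,c)$. Take $u$ from Proposition 3.5. By Lemma 2.6, the star is held by $T(xza,xb)$, $T(xza,xc)$, $R(x;z,a,b,u)$ and $R(x;z,a,u,c)$. The first two are triangle bases of sound cliques, and the last two are the stars of the two new sound wheels.

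By Lemma 1.2, every basis in $\mathcal S$ is frozen. ∎

**Remark 3.6.** Negating all labels preserves forbidden sets, locked triples, betweenness and wheels, and it reverses the signs of the triangle bases. Take $k$ disjoint copies of $G$, placed generically, and negate the labels in any subset of the copies. This gives $2^k$ chirotopes that differ pairwise on frozen bases. For every $r\ge4$, the mutation graph of uniform oriented matroids of rank $r$ on $n$ labeled elements therefore has $2^{\Omega(n)}$ components.

## 4 Conclusions

Ordering the zones of a Delaunay tiling independently, with one matching condition per tile, produces uniform oriented matroids of rank four that no sequence of mutations makes realizable. Together with Ringel's theorem, this settles the Cordovil–Las Vergnas conjecture rank by rank: the mutation graphs of rank $r$ are connected for all $n$ if and only if $r\le3$.

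Three questions are not answered here. First, our example is extremely large, mostly because of Lemma 3.3, and we do not know the smallest size for which connectivity fails. Second, we freeze only some of the bases, so we do not decide Las Vergnas's conjecture that every uniform oriented matroid admits a mutation. Third, we do not control whether the rank three contractions of our example are realizable. A variant with a realizable contraction would give a planar point set in general position whose fine zonotopal tilings, which index the spline families of [9], are not connected by flips.
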